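\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[a4paper,margin=27mm]{geometry}

\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{pet}{Positive energy theorem}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\supp}{supp}
\newcommand{\E}{\mathcal E}
\newcommand{\hg}{\hat g}
\newcommand{\eps}{\varepsilon}

\title[Total mean curvature of fill-ins]{Gromov's total mean curvature conjecture:\\ the optimal integrability exponent, without spin}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gromov conjectured that the total mean curvature of the boundary of a compact Riemannian $n$-manifold is bounded above in terms of the boundary metric and a lower scalar curvature bound. B\"ar showed that for $n\ge3$ some control of the negative part $H_-$ of the mean curvature is also needed. We prove that a bound for $H_-$ in $L^q$ suffices if and only if $q\ge 2(n-1)/n$. The estimate is linear, has the optimal scalar curvature coefficient, and holds in all dimensions with no spin assumption. Earlier results required $H\ge0$, or a spin structure and a pointwise bound for $H_-$. We also prove the spacetime version of the conjecture, for initial data satisfying the dominant energy condition, in all dimensions and without spin.
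\end{abstract}

\maketitle

\section{Introduction}

Let $(\Sigma,\gamma)$ be a closed Riemannian manifold of dimension $n-1\ge2$, possibly disconnected or non-orientable. A \emph{fill-in} is a compact Riemannian manifold $(\Omega^n,g)$ with boundary $(\Sigma,\gamma)$. Write $R$ for its scalar curvature and $H$ for the mean curvature of the boundary, so that $H=n-1$ for the unit ball. Put $H_\pm=\max(\pm H,0)$. The symbol $\fint$ denotes an average, and $\|f\|_q=(\fint_\Sigma|f|^q)^{1/q}$.

Gromov \cite[p.~232]{Gromov} conjectured that $\int_\Sigma H$ is bounded above in terms of $(\Sigma,\gamma)$ and a lower bound for $R$. The model case is the Shi--Tam theorem \cite{ST}, in which $R\ge0$, $H>0$ and $\Sigma$ is a convex Euclidean hypersurface. Mantoulidis--Miao \cite{MM} and Shi--Wang--Wei \cite{SWW} treated arbitrary metrics on spheres, still with $H>0$. The best previous results are the following.

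\begin{itemize}
\item For \emph{spin} fill-ins, B\"ar \cite{Baer1} and Frenck--Hanke--Hirsch \cite{FHH} bounded $\int H$ in terms of the given data and $\|H_-\|_\infty$. If $R\ge-n(n-1)\kappa^2$, B\"ar's estimate reads $\fint H\le C(\Sigma,\gamma)+(n-1)\kappa+\|H_-\|_\infty$.
\item Without spin, the conjecture holds when $H\ge0$, by \cite{FHH} and Wang--Wei \cite{WW}. For $n\ge8$ this uses the recent hyperbolic positive mass theorem \cite{HKLZ}.
\item With no condition on $H_-$ the conjecture is false for every $n\ge3$, by B\"ar \cite{Baer2}; see also \cite{Unb}.
\item Raulot \cite{Raulot} proved a spacetime version for spin initial data sets with $3\le n\le7$.
\end{itemize}

This leaves two questions. How much control of $H_-$ does the conjecture need? And is there any bound for non-spin fill-ins when $H$ changes sign? We answer both. Throughout,
\[
p=\frac{2(n-1)}{n}.
\]

\begin{main}\label{A}
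For every closed $(\Sigma^{n-1},\gamma)$, $n\ge3$, there is a constant $C=C(\Sigma,\gamma)$ such that every fill-in with $R\ge-n(n-1)\kappa^2$, $\kappa\ge0$, satisfies
\begin{align}
\fint_\Sigma H_+&\le C+(n-1)\kappa+2\,\|H_-\|_p,\label{A1}\\
\fint_\Sigma H&\le C+\max\{(n-1)\kappa,\ \|H_-\|_\infty\}.\label{A2}
\end{align}
\end{main}

\begin{main}\label{B}
Let $n\ge3$ and $1\le q<p$. There are a metric $\gamma$ on $S^{n-1}$ and a sequence of fill-ins of $(S^{n-1},\gamma)$, diffeomorphic to the ball and with $R>0$, for which $\|H_-\|_q$ stays bounded and $\int H\to\infty$.
\end{main}

Thus Gromov's conjecture holds under an $L^q$ bound for $H_-$ exactly when $q\ge 2(n-1)/n$. To my knowledge \eqref{A1} is the first such estimate with any finite exponent, even for $n=3$, where $p=4/3$. Note that $p$ is smaller than the scale-invariant exponent $n-1$, so $H_-$ is not a small perturbation at small scales. Inequality \eqref{A2} removes the spin assumption from B\"ar's theorem.

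Hyperbolic balls show that the coefficient of $\kappa$ is optimal. The factor $2$ in \eqref{A1} cannot be replaced by a number below $1$. To see this, take the scalar-flat metrics $dt^2+(t/\eps)^{4/n}g_{\rm flat}$ of \cite{Baer2} on $[\eps,b\eps]\times T^{n-1}$, and let $\eps\to0$ and then $b\to\infty$. I do not know the best factor.

For an initial data set $(\Omega,g,K)$ put
\[
2\mu=R+(\tr K)^2-|K|^2,\qquad J=\dv K-d\tr K,\qquad P=\tr_{\partial\Omega}K .
\]

\begin{main}\label{C}
Let $(\Omega^n,g,K)$, $n\ge3$, be a compact initial data set with $2(\mu-|J|)\ge-\lambda^2$, $\lambda\ge0$, and with $H\ge|P|$ on $\partial\Omega$. Then every component $(\Sigma,\gamma)$ of $\partial\Omega$ satisfies
\[
\fint_\Sigma\sqrt{H^2-P^2}\le C(\Sigma,\gamma)+\lambda .
\]
\end{main}

The total mean curvature theorem of \cite{Raulot} is the case where $\Omega$ is spin, $n\le7$, $\lambda=0$ and $H>|P|$.

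Apart from standard elliptic theory and the Bartnik--Shi--Tam extension, the only deep input is the following statement.

\begin{pet}
Let $(M^n,g,K)$, $n\ge3$, be a connected oriented initial data set without boundary. Suppose that the complement of a compact set is diffeomorphic to the exterior of a ball in $\mathbb R^n$, and that there $K=0$ and
\[
g_{ij}=(1+E|x|^{2-n})\delta_{ij}+O(|x|^{2-n-\eps})
\]
for some $\eps>0$, with the corresponding decay of all derivatives. If $\mu>|J|$ everywhere, then $E\ge0$.
\end{pet}

This is due to Schoen--Yau \cite{SY} for $n=3$, to Eichmair \cite{Eichmair} for $n\le7$, and to Brendle--Wang \cite[Theorem~1.1]{BW} for all $n\ge4$; see also \cite{HKLZ}. The 2026 preprint \cite{BW} is therefore needed only for $n\ge8$. For spin fill-ins, our proof of \eqref{A1} uses no positive energy theorem.

\subsection*{Method}
We work with initial data carrying an extra one-form, the drift. A harmonic function with a nonlinear boundary condition produces a drift and a tensor $K$ that make the outer null expansion $\theta_+$ positive, at a cost controlled by $\|H_-\|_p$ (Section~\ref{sec:A}). We then show that a positive lower bound for $\theta_+$ gives an upper bound for $\int\theta_-$, with no sign condition on $\theta_-$ (Theorem~\ref{D}). For this we attach collars that are almost null. Along them the constraint inequalities become a \emph{linear} ordinary differential inequality for $\theta_-$, which can be localized on $\Sigma$ and carried to a round sphere.

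Several ideas come from earlier work. Lorentzian boosts were used against negative mean curvature in \cite{FHH}, through the spinorial theorem of \cite{KKL}. The potential $h$ below is that of Gromov's $\mu$-bubbles \cite{Gromov}. Our use of an outgoing null cone is in the spirit of \cite{Sauter}. Our Jang equation is modelled on that of Bray--Khuri \cite{BK}, and we avoid its blow-up as in \cite{BW}. The exponent $4/3$ also occurs in the mass of zero area singularities \cite{BJ}.

\section{Data sets with drift}

Put $m=n-1$. All manifolds and tensors are smooth. A \emph{data set} $(M^n,g,K,X)$ consists of a Riemannian manifold, a symmetric $2$-tensor $K$ and a one-form $X$. For tangent vectors $\omega$ with $|\omega|\le1$ define
\begin{equation}\label{E}
\E(\omega)=2\mu-2J(\omega)+2\dv X-|X|^2+2K(X,\omega)+\tfrac1mX(\omega)^2 .
\end{equation}
We write $\E>c$ if this holds for all such $\omega$ at all points. For $X=0$, the condition $\E>0$ means $\mu>|J|$. On a hypersurface $\Sigma$ with unit normal $N$ put
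\[
P=\tr_\Sigma K,\qquad \alpha=K(N,\cdot)|_{T\Sigma},\qquad \theta_\pm=H-X(N)\pm P .
\]
On a boundary, $N$ points outward unless stated otherwise.

If $K=\frac hm g$ for a function $h$, then $P=h$, $\alpha=0$, $J=-dh$, and
\begin{equation}\label{S}
\begin{split}
\E(\omega)&=R+2\dv X-|X|^2+h^2+2dh(\omega)+\tfrac1m\bigl(h+X(\omega)\bigr)^2\\
&\ge S(g,X,h):=R+2\dv X-|X|^2+h^2-2|dh| .
\end{split}
\end{equation}
Suppose in addition that $X=-m\,d\log w$. Put $\tilde g=w^2g$, $\tilde h=h/w$ and $\tilde K=\frac{\tilde h}m\tilde g$. Then $2(\tilde\mu-|\tilde J|)=\tilde R+\frac nm\tilde h^2-2|d\tilde h|_{\tilde g}$, and the conformal transformation laws give
\begin{equation}\label{conf}
\begin{gathered}
2w^2(\tilde\mu-|\tilde J|)=R+2\dv X-\tfrac{m-1}m|X|^2+\tfrac nmh^2-2\bigl|dh+\tfrac hmX\bigr|,\\
w(\tilde H\pm\tilde h)=\theta_\pm .
\end{gathered}
\end{equation}

The following estimate is proved in Section~\ref{sec:D}.

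\begin{main}\label{D}
For every closed $(\Sigma^m,\gamma)$, $m\ge2$, there is a constant $C_0>0$ with the following property. Let $M$ be a compact data set with $\E>0$. Suppose that $\alpha=0$ and $\theta_+\ge a$ on $\partial M$, for a constant $a>0$. If $(\Sigma,\gamma)$ is a union of components of $\partial M$, then
\[
\fint_\Sigma\theta_-\le \frac{C_0}a .
\]
\end{main}

\section{Proof of Theorem \ref{A}}\label{sec:A}

We discard closed components of $\Omega$. To prove \eqref{A2}, take $X=0$ and $K=\frac hmg$, where $h$ is the constant $\max\{m\kappa,\|H_-\|_\infty\}+\sqrt{C_0}$. Then $\E=R+\frac nmh^2>0$ and $\theta_+\ge\sqrt{C_0}$. Theorem~\ref{D} gives $\fint(H-h)\le\sqrt{C_0}$, which is \eqref{A2}.

For \eqref{A1}, fix a constant $\eta>m\kappa$ and a smooth function $V\ge H_-$ on $\Sigma$.

\subsection{Absorbing the negative mean curvature}
Put
\[
\ell=\frac n{n-2},\qquad G(u)=\frac\eta m\,(u^\ell-1),
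\]
so that $p=1+1/\ell$. Consider the problem
\begin{equation}\label{robin}
\Delta u=0\ \text{ in }\Omega,\qquad \ell\,\partial_Nu=\bigl(V-G(u)\bigr)u\ \text{ on }\Sigma .
\end{equation}
The constant $1$ is a subsolution and every large constant is a supersolution. Monotone iteration and elliptic regularity give a smooth solution $u\ge1$. Write $G=G(u)\ge0$ and set
\[
X=-\ell\,d\log u,\qquad h=\eta+G,\qquad K=\tfrac hmg,\qquad w=u^{\ell/m}.
\]

\begin{lemma}\label{absorb}
These data have the following properties.
\begin{enumerate}
\item $\theta_+=H+V+\eta\ge\eta$ and $\theta_-=H+V-\eta-2G\ge H_+-\eta-2G$.
\item $\|G\|_p\le\|V\|_p$ on $\Sigma$.
\item $\tilde\mu>|\tilde J|$ in the notation of \eqref{conf}. If $n\ge4$, then also $\E>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{robin}, $-X(N)=V-G$.

(2) Since $u$ is harmonic, $\int_\Sigma\phi(u)\partial_Nu=\int_\Omega\phi'(u)|du|^2\ge0$ for every smooth nondecreasing $\phi$. By approximation, $\int_\Sigma\phi(u)\partial_Nu\ge0$ for continuous nondecreasing $\phi$ as well. The function
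\[
\phi(u)=\frac{G(u)^{p-1}}u=\Bigl(\frac\eta m\,(1-u^{-\ell})\Bigr)^{1/\ell}
\]
is nondecreasing on $[1,\infty)$. This is where the value of $p$ enters. Hence $\int_\Sigma G^{p-1}(V-G)\ge0$, and H\"older's inequality gives the claim.

(3) We have $\dv X=|X|^2/\ell$ and $dh=-(G+\frac\eta m)X$. Therefore $dh+\frac hmX=-\frac{n-2}mGX$. For $y\in\mathbb R$ put
\begin{align*}
\Pi(y)&=R+\frac{(n-2)^2}{nm}y^2-\frac{2(n-2)}mGy+\frac nmh^2\\
&=R+\frac{((n-2)y-nG)^2}{nm}+\frac nm(h^2-G^2).
\end{align*}
Since $h^2-G^2\ge\eta^2>m^2\kappa^2$, we have $\Pi>0$. Substitution in \eqref{conf} and \eqref{S} gives
\[
2w^2(\tilde\mu-|\tilde J|)=\Pi(|X|),\qquad
\E(\omega)=\Pi(X(\omega))+\frac{n-4}n\bigl(|X|^2-X(\omega)^2\bigr).\qedhere
\]
\end{proof}

We claim that, for a constant $C_0=C_0(\Sigma,\gamma)>0$,
\begin{equation}\label{claim}
\fint_\Sigma\theta_-\le C_0/\eta .
\end{equation}
Given this, Lemma~\ref{absorb} yields
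\[
\fint_\Sigma H_+\le\eta+C_0/\eta+2\|G\|_1\le\eta+C_0/\eta+2\|V\|_p .
\]
Take $\eta=m\kappa+\sqrt{C_0}$ and let $V\to H_-$ uniformly. This proves \eqref{A1} with $C=2\sqrt{C_0}$.

For $n\ge4$, \eqref{claim} follows from Theorem~\ref{D} and Lemma~\ref{absorb}. For $n=3$ we pass to the orientation cover, which is spin and whose boundary is the orientation cover of $\Sigma$. We then use the following argument, which is valid in every dimension.

\subsection{Proof of \eqref{claim} for spin fill-ins}
We adapt the argument of \cite{Baer1} to a variable potential. We work on $(\Omega,\tilde g)$, with Clifford multiplication $c$ and Dirac operator $D$. On $\Sigma$ write $\psi=\psi_++\psi_-$ according to the eigenvalues $\pm1$ of $-ic(N)$. The boundary Dirac operator $\tilde{\mathcal D}$ is self-adjoint and interchanges the two eigenbundles $\mathbf S^\pm$.

Put $\phi=\frac n{2m}\tilde h>0$. If $D\psi=i\phi\psi$, the real one-form $\xi(v)=-\langle ic(v)\psi,\psi\rangle$ satisfies
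\[
|\xi|\le|\psi|^2,\qquad \dv\xi=2\phi|\psi|^2,\qquad \xi(N)=|\psi_+|^2-|\psi_-|^2 .
\]
By the divergence theorem, $\psi_+=0$ forces $\psi=0$. In the same way the adjoint problem $D\psi=-i\phi\psi$, $\psi_-=0$, has only the zero solution. These boundary conditions are elliptic \cite{BB}. So $D\psi=i\phi\psi$ has a smooth solution with any prescribed smooth $\psi_+$.

The integrated Lichnerowicz formula and $|\nabla\psi|^2\ge\frac1n|D\psi|^2$ give
\[
\int_\Sigma\langle\tilde{\mathcal D}\psi,\psi\rangle-\tfrac12\tilde H|\psi|^2\ \ge\ \int_\Omega\bigl(\tfrac14\tilde R-\tfrac mn\phi^2\bigr)|\psi|^2 .
\]
Add the identity $\frac12\int_\Sigma\tilde h\,\xi(N)=\frac12\int_\Omega\dv(\tilde h\xi)$. By Lemma~\ref{absorb}(3),
\[
\int_\Sigma\langle\tilde{\mathcal D}\psi,\psi\rangle-\tfrac12(\tilde H-\tilde h)|\psi_+|^2-\tfrac12(\tilde H+\tilde h)|\psi_-|^2
\ge\frac14\int_\Omega\bigl(\tilde R+\tfrac nm\tilde h^2-2|d\tilde h|\bigr)|\psi|^2\ge0 .
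\]
On $\Sigma$ write $\psi=w^{-(m-1)/2}\Psi$. By conformal covariance, $\tilde{\mathcal D}\psi=w^{-(m+1)/2}\mathcal D\Psi$, where $\mathcal D$ is the operator of $\gamma$. With the measure of $\gamma$, the inequality becomes
\[
\int_\Sigma\theta_-|\Psi_+|^2+\theta_+|\Psi_-|^2\le4\operatorname{Re}\int_\Sigma\langle\mathcal D\Psi_+,\Psi_-\rangle
\le\int_\Sigma\frac4\eta|\mathcal D\Psi_+|^2+\eta|\Psi_-|^2 .
\]
Since $\theta_+\ge\eta$, we get $\int\theta_-|\Psi_+|^2\le\frac4\eta\int|\mathcal D\Psi_+|^2$ for every section $\Psi_+$ of $\mathbf S^+$. Sum this over a fixed finite family with $\sum_j|\Psi_{+,j}|^2=1$. As $\Sigma$ has only finitely many spin structures, \eqref{claim} follows. \qed

\section{The Jang equation with drift}

\begin{proposition}\label{jang}
Let $(M,g,K,X)$ be a compact data set with $\E>-\eta^2$ for a constant $\eta\ge0$, and with $\theta_\pm>0$ on $\partial M$. Then there are a metric $\hg$ inducing the same boundary metric, a one-form $Y$, and a function $h\ge0$ vanishing near $\partial M$, such that
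\[
S(\hg,Y,h)>-\eta^2\ \text{ on }M,\qquad \hat H-Y(\hat N)\ge\sqrt{\theta_+\theta_-}\ \text{ on }\partial M .
\]
\end{proposition}

\begin{proof}
For a function $f$ put
\[
v=\sqrt{1+|df|^2},\quad\omega=\frac{\nabla f}v,\quad A=\frac{\nabla^2f}v,\quad \hg=g+df^2,\quad \xi=X(\omega),\quad K'=K+\frac\xi mg .
\]
Unmarked operations refer to $g$. For every one-form $\zeta$ we have
\begin{equation}\label{graph}
\hg^{ij}=g^{ij}-\omega^i\omega^j,\qquad\nabla_i\omega^j=\hg^{jk}A_{ik},\qquad\hat\nabla\zeta=\nabla\zeta-\zeta(\omega)A .
\end{equation}

\emph{Step 1: for each $\tau>0$ there is a solution of}
\begin{equation}\label{jangeq}
\tr_{\hg}(A-K')=\tau f,\qquad f|_{\partial M}=0 .
\end{equation}
The equation reads $\dv\omega-F(\omega)=\tau f$, where
\[
F(\omega)=\tr K-K(\omega,\omega)+\tfrac{n-|\omega|^2}mX(\omega).
\]
We use the continuity method with $F_s=sF+(1-s)X$, $0\le s\le1$. For $s=0$, the function $f=0$ is a solution. The linearization is invertible because $\tau>0$. By the theory of quasilinear elliptic equations \cite{GT}, it suffices to prove a $C^1$ bound independent of $s$.

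The maximum principle gives $\tau|f|\le\max|\tr K|$. Let $d$ be the distance to $\partial M$. For the functions $\pm Ld$, the expression $\dv\omega-F_s(\omega)$ tends uniformly to $\mp(H-X(N))-sP$ as $L\to\infty$ and $d\to0$. Since $H-X(N)>|P|$, these functions are upper and lower barriers on a fixed collar when $L$ is large. This bounds $|df|$ on $\partial M$.

At an interior maximum of $|df|$, \eqref{graph} shows that $\nabla_\omega\omega=0$, that $\dv(\nabla_\omega\omega)\le0$, and that $\nabla\omega$ is symmetric. Hence
\[
\omega(\dv\omega)=\dv(\nabla_\omega\omega)-\nabla_i\omega^j\nabla_j\omega^i-\Ric(\omega,\omega)\le C,
\qquad |\omega(F_s(\omega))|\le C
\]
at that point. Differentiating the equation along $\omega$ gives $\tau|df|^2/v\le C$. This completes Step 1.

\emph{Step 2: the scalar curvature of $\hg$.}
Put $\pi=A-K'$, $Q=\pi(\omega,\cdot)$ and $\Theta=\tr_{\hg}\pi$. Let $\mu',J'$ be the densities of $(g,K')$. The Schoen--Yau identity \cite{SY,BK}, valid for any $f$ and any symmetric tensor $K'$, is
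\begin{equation}\label{SYid}
\hat R+2\dv_{\hg}Q-2|Q|_{\hg}^2=2\mu'-2J'(\omega)+|\pi|_{\hg}^2+2\omega(\Theta)+\Theta^2+2\Theta\tr K' .
\end{equation}
To check it, let $\mu_A,J_A$ be the densities of $(g,A)$. The Gauss and Codazzi equations of the graph give $\hat R=2\mu_A-2J_A(\omega)$. From \eqref{graph},
\[
\dv_{\hg}Q=(J_A-J')(\omega)+\omega(\Theta)+\langle\pi,A\rangle-\pi(\omega,\omega)\tr A .
\]
Combining these with $|\pi|^2=|\pi|_{\hg}^2+2|Q|_{\hg}^2+\pi(\omega,\omega)^2$ and $\pi(\omega,\omega)=\tr\pi-\Theta$ gives \eqref{SYid}.

For our $K'$ we have $2\mu'=2\mu+2\xi\tr K+\frac nm\xi^2$ and $J'=J-d\xi$. By \eqref{graph}, $|X|_{\hg}^2=|X|^2-\xi^2$ and
\begin{align*}
\dv_{\hg}X+\omega(\xi)&=\dv X+\langle X,A(\omega,\cdot)\rangle_{\hg}-\xi\tr_{\hg}A\\
&=\dv X+\langle X,Q\rangle_{\hg}+K(X,\omega)-\xi\tr K-\xi^2-\xi\Theta .
\end{align*}
Set $Y=Q+X$. Adding twice the last identity to \eqref{SYid} gives
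\[
\hat R+2\dv_{\hg}Y-|Y|_{\hg}^2=\E(\omega)+|Q|_{\hg}^2+|\pi|_{\hg}^2+2\omega(\Theta)+\Theta^2+2\Theta\bigl(\tr K+\tfrac\xi m\bigr).
\]
For the solution of \eqref{jangeq}, $\Theta=\tau f$ and so $\omega(\Theta)\ge0$. Thus there are $\eps,C>0$, independent of $\tau$, with
\[
\hat R+2\dv_{\hg}Y-|Y|_{\hg}^2\ge-\eta^2+2\eps-C|\tau f| .
\]
Fix a smooth function $\Phi\ge0$ on $\mathbb R$ which vanishes near $0$, has bounded derivative, and satisfies $\Phi(t)^2\ge C|t|-\eps$. Put $h=\Phi(\tau f)$. Since $|df|_{\hg}\le1$,
\[
S(\hg,Y,h)\ge-\eta^2+\eps-2\tau\sup|\Phi'| .
\]
This exceeds $-\eta^2$ for small $\tau$.

\emph{Step 3: the boundary.}
On $\partial M$ we have $\omega=sN$ with $|s|<1$ and $v^{-2}=1-s^2$. Moreover $\hat N=N/v$, $\hat H=H/v$ and $\tr_{\partial M}A=sH$. Put $\beta=H-X(N)$. The equation $\Theta=0$ says $v^{-2}\pi(N,N)=P-s\beta$. Therefore
\[
\hat H-Y(\hat N)=\frac{\beta-s\pi(N,N)}v=v(\beta-sP)=\frac{(1-s)\theta_++(1+s)\theta_-}{2\sqrt{1-s^2}}\ge\sqrt{\theta_+\theta_-}.\qedhere
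\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}, given Theorem \ref{D}]
Let $\eta=\lambda+\sqrt{C_0}$. Choose a $C^1$-small one-form $X$ with $X(N)<0$. Then $\E>-\eta^2$ and $\theta_\pm>H\pm P\ge0$. Take $(\hg,Y,h)$ from Proposition~\ref{jang}. By \eqref{S}, the data set $(\Omega,\hg,\frac{h+\eta}m\hg,Y)$ has $\E\ge S(\hg,Y,h)+\eta^2>0$. Its boundary has $\alpha=0$, $\theta_+\ge\eta$ and $\theta_-\ge\sqrt{H^2-P^2}-\eta$. Theorem~\ref{D} gives
\[
\fint_\Sigma\sqrt{H^2-P^2}\le\eta+C_0/\eta\le\lambda+2\sqrt{C_0}.\qedhere
\]
\end{proof}

\section{Gluing and almost null collars}

Let $g=dt^2+\gamma_t$, let a prime denote $\partial_t$, and use the normal $\partial_t$ on the slices. Put $A=\frac12\gamma_t'$, so that $R=R_{\gamma_t}-2H'-H^2-|A|^2$. For $\omega=\omega_0\partial_t+\omega^T$ we have
\begin{equation}\label{principal}
\E(\omega)=-(1-\omega_0)\theta_+'-(1+\omega_0)\theta_-'-2\alpha'(\omega^T)+\mathcal R .
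\end{equation}
Here $\mathcal R$ is a smooth function of $\omega$, of $\gamma_t$, of $\mathcal U=(\gamma_t',K,X)$, and of tangential derivatives of $\gamma_t$ and $\mathcal U$.

If $X=0$ and $K=k\,dt^2+B_t$ with $B_t$ tangential, put $\chi_\pm=A\pm B$, so that $\theta_\pm=\tr\chi_\pm$. Then $J(\partial_t)=kH-\langle A,B\rangle-P'$, and
\begin{equation}\label{constraints}
\begin{split}
2\bigl(\mu\pm J(\partial_t)\bigr)&=R_{\gamma_t}-2\theta_\pm'\pm2k\theta_\pm-\theta_+\theta_--|\chi_\pm|^2,\\
J^T&=\dv_{\gamma_t}B-d(P+k),
\end{split}
\end{equation}
where $d$ is the differential on the slice. In this case $\E>0$ holds if and only if both $\mu\pm J(\partial_t)$ are positive and their product exceeds $|J^T|^2$.

We will twice \emph{adjust a boundary metric}. If $\E>0$ and $\gamma^*$ is sufficiently $C^2$-close to the boundary metric $\gamma_0$, replace $\gamma_t$ by $\gamma_t+\zeta(t)(\gamma^*-\gamma_0)$, with $\zeta$ a fixed cutoff. This makes $\gamma^*$ the boundary metric. It preserves $\E>0$ and $\alpha$, and changes $\theta_\pm$ arbitrarily little.

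\begin{lemma}\label{glue}
Let $M_1,M_2$ be data sets with $\E>0$. Let the closed manifold $\Sigma$ be a union of boundary components of each, with the same induced metric and with $\alpha=0$ on both sides. Compute $\theta^1_\pm$ and $\theta^2_\pm$ with the normal pointing out of $M_1$ and into $M_2$. Suppose that, for a constant $c>0$,
\[
\theta_+^2<c\,\theta_+^1,\qquad\theta_-^2<c^{-1}\theta_-^1 .
\]
Then $M_1\cup_\Sigma M_2$ carries smooth data with $\E>0$ which agree with the given data outside any prescribed neighbourhood of $\Sigma$. If $c=1$ and $K=0$ near $\Sigma$, then $K$ is unchanged.
\end{lemma}

\begin{proof}
First let $c=1$. As in \cite{Miao}, join the two Gaussian collars along $t=0$ and mollify $\gamma_t,K,X$ in $t$. Use an even kernel $\varrho_\delta$, supported in $[-\delta,\delta]$ and nonincreasing in $|t|$. Since $\gamma_t$ is continuous, the new $\mathcal U$ is the mollification $\mathcal U_\delta$ of the old one. Moreover $\mathcal U_\delta'=\varrho_\delta[\mathcal U]+(\mathcal U')_\delta$, where $[\mathcal U]$ is the jump and $\mathcal U'$ is the piecewise derivative. By \eqref{principal}, the jump contributes
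\[
\varrho_\delta(t)\bigl\{(1-\omega_0)(\theta_+^1-\theta_+^2)+(1+\omega_0)(\theta_-^1-\theta_-^2)+O(\delta)\bigr\}\ge c_1\varrho_\delta(t)
\]
to $\E$, where $c_1>0$ is independent of small $\delta$.

For $|t|\le\delta$, the mass of the kernel centred at $t$ that lies on the other side of $0$ is at most $\delta\varrho_\delta(t)$. So all remaining quantities in \eqref{principal} differ by $O(\delta+\delta\varrho_\delta(t))$ from their one-sided limits at $0$ on the side of $t$. Let $e_0>0$ be a lower bound for $\E$ on both sides of $\Sigma$. For small $\delta$, the mollified data satisfy
\[
\E\ge e_0-C\delta+(c_1-C\delta)\varrho_\delta(t)>0\qquad(|t|\le\delta).
\]
For $|t|\ge\delta$ the mollified data are $O(\delta)$-close in $C^2$ to the original data. We can therefore interpolate back to the original data with a fixed cutoff.

For general $c$ we insert a boost. On $\Sigma\times[0,\eps]$, with $t=\eps s$, take $X=0$ and
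\[
\theta_\pm=c^{\pm s}\bigl(\theta^1_\pm-\delta(1+s)\bigr),\qquad\chi_\pm=\frac{\theta_\pm}m\gamma_t,\qquad k=\frac{\log c}\eps .
\]
Here $\gamma_t$ solves $\gamma_t'=\frac1m(\theta_++\theta_-)\gamma_t$, starting from the given metric. By \eqref{constraints},
\[
\mu\pm J(\partial_t)=\delta c^{\pm s}/\eps+O(1),\qquad J^T=O(1).
\]
Fix $\delta>0$ so small that $\theta_\pm>\theta^2_\pm$ at $s=1$. For small $\eps$ the collar has $\E>0$, and $\gamma_\eps\to\gamma_0$ smoothly as $\eps\to0$. Adjust the boundary metric of $M_2$ to $\gamma_\eps$, and apply the case $c=1$ at both ends of the collar.
\end{proof}

\begin{definition}
Let $\Sigma^m$ be closed and oriented, $\gamma$ a metric and $z$ a function on $\Sigma$. The pair $(\gamma,z)$ is \emph{realized} if $(\Sigma,\gamma)$ is the oriented boundary of a compact oriented data set with $\E>0$ such that, for some constant $a>0$,
\[
\alpha=0,\qquad\theta_+\ge a,\qquad a\,\theta_-\ge z .
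\]
\end{definition}

By Lemma~\ref{glue} with $c=a'/a$, we may attach to such a data set any $M_2$ with $\E>0$, boundary metric $\gamma$ and $\alpha=0$, provided that
\begin{equation}\label{attach}
\theta^2_+<a'\quad\text{and}\quad a'\theta^2_-<z\qquad\text{for some constant }a'>0 .
\end{equation}

\begin{lemma}[Almost null collars]\label{null}
Let $\gamma_s$, $0\le s\le s_1$, be a path of metrics on $\Sigma$. Put $\chi=\frac12\partial_s\gamma_s$ and $\vartheta=\tr_{\gamma_s}\chi$. Assume that $\vartheta>0$, and that $\vartheta$ is constant on $\Sigma$ for $s=0$ and for $s=s_1$. Let $b,z$ be functions on $\Sigma\times[0,s_1]$, and put
\[
T=\vartheta b-\vartheta^2-|\chi|^2,\qquad U=\dv_{\gamma_s}\chi-db-d(\partial_s\log\vartheta).
\]
Suppose that
\begin{equation}\label{ode}
T>0,\qquad\partial_sz+bz<\vartheta\bigl(R_{\gamma_s}-|U|^2/T\bigr).
\end{equation}
If $(\gamma_0,z_0)$ is realized and $z_0>z(\cdot,0)$, then $(\gamma_{s_1},z_1)$ is realized for every $z_1<z(\cdot,s_1)$.
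\end{lemma}

\begin{proof}
Put $t=\eps s$ and $g=dt^2+\gamma_s$, so that $A=\chi/\eps$. Take $X=0$ and
\[
B=\frac\chi\eps-\frac{\eps z}{2m\vartheta}\gamma_s,\qquad k=\frac{b-\vartheta+\partial_s\log\vartheta}\eps .
\]
Then $\theta_-=\eps z/(2\vartheta)$ and $\theta_+=2\vartheta/\eps-\theta_-$. By \eqref{constraints},
\begin{align*}
2(\mu+J(\partial_t))&=4\eps^{-2}T+O(1),\\
2(\mu-J(\partial_t))&=R_{\gamma_s}-\vartheta^{-1}(\partial_sz+bz)+O(\eps^2),\\
J^T&=\eps^{-1}U+O(\eps).
\end{align*}
So \eqref{ode} gives $\E>0$ for small $\eps$. At $s=0$, condition \eqref{attach} holds for $z_0$ with $a'=2\vartheta/\eps+1$, once $\eps$ is small. We attach the collar. At $s=s_1$, the constant $a=2\vartheta/\eps-1$ satisfies $\theta_+\ge a$ and $a\theta_-\ge z_1$ for small $\eps$.
\end{proof}

The next lemma changes the metric and localizes $z$ at the same time. Its constants do not depend on $z$, however negative $z$ may be.

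\begin{lemma}\label{transfer}
Let $\gamma_0<\gamma_1$ be metrics on $\Sigma$ and let $\varphi\in C^\infty(\Sigma)$. There are constants $c,C>0$, depending only on $\gamma_0,\gamma_1,\varphi$, such that if $(\gamma_0,z_0)$ is realized, then so is $(\gamma_1,\,c\varphi^2z_0-C)$.
\end{lemma}

\begin{proof}
After scaling $\varphi$ we may assume $\varphi^2\le\frac12$. Choose $\eps>0$ with $e^{-2\eps}\gamma_1>\gamma_0$, and set
\[
\gamma_s=e^{2\eps s}\bigl((1-\zeta(s))\gamma_0+\zeta(s)e^{-2\eps}\gamma_1\bigr),\qquad0\le s\le1 .
\]
Here $\zeta$ increases from $0$ to $1$ and $\zeta'(0)=\zeta'(1)=0$. Then $\vartheta>0$, and $\vartheta=m\eps$ at both ends. Fix a constant $L$ with $\vartheta L\ge\vartheta^2+|\chi|^2$.

Choose a constant $\delta\in(0,\frac14]$ with $\delta|z_0|\le1$, and put
\[
F=\varphi^2+\delta,\qquad\beta=F+s(1-F),\qquad b=L+\partial_s\log\beta=L+\frac{1-F}\beta .
\]
The constants below are independent of $\delta$ and $z_0$. We have $T\ge\vartheta/(4\beta)$, $db=-dF/\beta^2$ and $|dF|^2\le CF$. Since $0<\beta\le1$, there is a constant $C_1>0$ with
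\[
e^{Ls}\beta\,\vartheta\bigl(R_{\gamma_s}-|U|^2/T\bigr)>-C_1\bigl(1+F/\beta^2\bigr).
\]
Define $z$ by $z(\cdot,0)=z_0-1$ and $\partial_s(e^{Ls}\beta z)=-C_1(1+F/\beta^2)$. Then \eqref{ode} holds. Since $\int_0^1F\beta^{-2}\,ds=1$,
\[
e^Lz(\cdot,1)=F(z_0-1)-2C_1>\varphi^2z_0-2-2C_1 .
\]
Now apply Lemma~\ref{null}.
\end{proof}

\section{Proof of Theorem \ref{D}}\label{sec:D}

Let $\sigma$ be the unit round metric on $S^m$. We first prove a version of the Liu--Yau inequality \cite{LY} with drift.

\begin{proposition}\label{LYprop}
Let $M$ be a compact oriented data set with $\E>0$ and boundary $(S^m,r^2\sigma)$. If $\theta_\pm>0$, then $\fint\sqrt{\theta_+\theta_-}\le m/r$.
\end{proposition}

\begin{proof}
We may assume that $M$ is connected and, by scaling, that $r=1$. Suppose the inequality fails. Choose a function $0<H_1<\sqrt{\theta_+\theta_-}$ with $\fint H_1>m$. Proposition~\ref{jang} with $\eta=0$ gives data $(\hg,\frac hm\hg,Y)$ on $M$. They have $S>0$, $h=0$ near the boundary, and $\hat H-Y(\hat N)>H_1$.

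\emph{An end of negative energy.}
We use the Bartnik--Shi--Tam extension \cite[Theorem~2.1 and Lemma~4.2]{ST}. There is a scalar-flat metric $u^2dr^2+r^2\sigma$ on $\{r\ge1\}$ whose slices have mean curvature $H_r=m/(ru)$, with the prescribed $H_1$. It satisfies $u=1+m_0r^{2-n}+O(r^{1-n})$ for a constant $m_0$, and $\int_{S_r}(m/r-H_r)$ is nonincreasing in $r$. This integral is negative at $r=1$ and tends to a positive multiple of $m_0$. Hence $m_0<0$, and $H_{r_1}>m/r_1$ pointwise for some large $r_1$.

On the annulus $1\le r\le r_1$ take $K=0$ and the drift $\eps Z$, where $\dv Z=1$. Then $S>0$ there for small $\eps>0$. On $\{|x|\ge1\}\subset\mathbb R^n$ take $K=0$, zero drift, and the metric
\[
\bigl(1-\eps|x|^{2-n}-\eps|x|^{1-n}\bigr)^{4/(n-2)}\delta_{ij},
\]
scaled so that its boundary sphere has radius $r_1$. This metric has $R>0$ and negative energy, and the mean curvature of its boundary sphere tends to $m/r_1$ as $\eps\to0$.

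For small $\eps$, Lemma~\ref{glue} with $c=1$ joins the three pieces. Near the two interfaces $K=0$, so $S=\E(0)>0$ there. We obtain a one-ended asymptotically flat manifold $(M_\infty,g)$ of negative energy, with compactly supported $Y$ and $h$, such that $S(g,Y,h)>0$.

\emph{Removing the drift.}
Consider the quadratic form
\[
\mathcal Q(\psi)=\int|2d\psi+\psi Y|^2=\int4|d\psi|^2+\bigl(|Y|^2-2\dv Y\bigr)\psi^2 .
\]
Let $\dot H^1$ be the completion of $C_c^\infty(M_\infty)$ in the Dirichlet norm. On $\dot H^1$, the form $\mathcal Q$ is a nonnegative compact perturbation of $4\int|d\psi|^2$. If $\psi\in\dot H^1$ and $\mathcal Q(\psi)=0$, then $2d\psi=-\psi Y$. So $\psi$ vanishes near infinity, and hence everywhere. Thus $\mathcal Q$ is coercive and has a unique minimizer $\psi$ on $1+\dot H^1$.

This minimizer solves $4\Delta\psi=(|Y|^2-2\dv Y)\psi$. Since $|\psi|$ is also a minimizer, $\psi\ge0$, and the strong maximum principle gives $\psi>0$. Near infinity $\psi$ is harmonic, so $\psi=1+b|x|^{2-n}+O(|x|^{3/2-n})$, with the corresponding decay of derivatives. Integration by parts gives
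\[
\lim_{r\to\infty}4\int_{|x|=r}\psi\,\partial_N\psi=\mathcal Q(\psi)\ge0,
\]
and so $b\le0$.

Put $w=\psi^{2/m}$ and $X=-m\,d\log w=-2\,d\log\psi$. Then
\[
2\dv X-|X|^2=-4\Delta\psi/\psi=2\dv Y-|Y|^2 .
\]
By \eqref{conf},
\[
2w^2(\tilde\mu-|\tilde J|)\ge S(g,Y,h)+\tfrac1m\bigl(|X|-|h|\bigr)^2>0 .
\]
The tensor $\tilde K$ has compact support, and $\tilde g=w^2g$ has negative energy because $b\le0$. This contradicts the positive energy theorem.
\end{proof}

Next we remove the sign condition on $\theta_-$.

\begin{proposition}\label{round}
If $(r^2\sigma,z_0)$ is realized on $S^m$, then $\fint z_0\le m^2/r^2$. Consequently, for every metric $\gamma$ on $S^m$ there is a constant $C(\gamma)$ such that $\int z\,dv_\sigma\le C(\gamma)$ whenever $(\gamma,z)$ is realized.
\end{proposition}

\begin{proof}
By scaling, let $r=1$. If the first claim fails, choose $z_*<z_0$ with $\fint z_*>m^2$. Take $\gamma_s=e^{2s}\sigma$ and a constant $b$ in Lemma~\ref{null}. Then $\vartheta=m$, $T=m(b-n)$ and $U=0$. The function
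\[
\bar z=m^2e^{-2s}+(z_*-m^2)e^{-ns}
\]
solves $\partial_s\bar z+n\bar z=mR_{\gamma_s}$. For large $s$ it is positive, and
\[
\sqrt{\bar z}=me^{-s}\Bigl(1+\frac{z_*-m^2}{2m^2}e^{(2-n)s}+O(e^{2(2-n)s})\Bigr).
\]
Fix $s_1$ with $\bar z(\cdot,s_1)>0$ and $\fint\sqrt{\bar z(\cdot,s_1)}>me^{-s_1}$.

For small $\delta>0$, put $b=n+\delta$ and solve $\partial_sz+bz=mR_{\gamma_s}-\delta$ with $z(\cdot,0)=z_*$. Then \eqref{ode} holds, and $z$ is close to $\bar z$ on $[0,s_1]$. So $(e^{2s_1}\sigma,z_1)$ is realized for some $z_1>0$ with $\fint\sqrt{z_1}>me^{-s_1}$. The realizing data set has $\theta_\pm>0$ and $\theta_+\theta_-\ge z_1$. This contradicts Proposition~\ref{LYprop}.

For the second claim, choose $r$ with $r^2\sigma>\gamma$ and apply Lemma~\ref{transfer} with $\varphi=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
\emph{Reduction to realized pairs.}
Glue two copies of $M$ along $\partial M\setminus\Sigma$. In the notation of Lemma~\ref{glue} we have $\theta_\pm^2=-\theta_\mp^1$ there. Since $\theta_+^1>0$, the hypothesis of that lemma holds for large $c$. Then pass to the orientation cover. These steps replace $\Sigma$ by a fixed oriented finite cover and do not change averages.

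It therefore suffices to prove the following. For a closed oriented $(\Sigma,\gamma)$, the integral $\int z\,dv_\gamma$ is bounded above over all realized pairs $(\gamma,z)$. The theorem follows by taking $z=a\theta_-$. We may assume that $\Sigma$ is an oriented boundary, since otherwise no pair is realized.

\emph{Fixed choices.}
Fix a compact oriented manifold $W$ with boundary $-\Sigma$. Give it a metric $g_W$ which equals $dt^2+2\gamma$ near the boundary. Given $x\in\Sigma$, choose a smoothly embedded closed $n$-ball $\mathcal B\subset W$ with $\mathcal B\cap\Sigma=\overline{D}$, where $D$ is an open disc around $x$. For example, take a smooth convex body with one flat face in a half-space chart. Identify $\partial\mathcal B$ with $S^m$, and let $\gamma_{\mathcal B}$ and $H_{\mathcal B}$ be its metric and mean curvature.

Let $\varphi\in C_c^\infty(D)$, and let $c,C$ be the constants of Lemma~\ref{transfer} for $\gamma<2\gamma$ and $\varphi$. Fix a constant $\Lambda$ with
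\[
2\Lambda^2>C,\qquad R_{g_W}+\tfrac nm\Lambda^2>0,\qquad\Lambda\ge1+\max|H_{\mathcal B}| .
\]
Equip $W$ with $K=\frac\Lambda mg_W$ and $X=0$, so that $\E>0$. None of these choices depends on $z$.

\emph{Making the boundary standard outside $D$.}
Let $(\gamma,z)$ be realized. Then $(2\gamma,c\varphi^2z-C)$ is realized by some $M_1$. Put $y=c\varphi^2z/(4\Lambda)$, and choose $0\le\zeta\in C_c^\infty(D)$ with $\zeta=1$ on $\supp\varphi$. On $\Sigma\times[-\delta,0]$ consider
\[
g=dt^2+\bigl(1+\tfrac2mty-Lt^2\zeta\bigr)\,2\gamma,\qquad K=\frac{\Lambda-y}m\,g,\qquad X=0 .
\]
At $t=0$ we have $H=y$, so $\theta_+=\Lambda$ and $\theta_-=2y-\Lambda$. The constant $L$ contributes $2mL\zeta$ to the scalar curvature at $t=0$. For large $L$ we thus have $\E>0$ along $t=0$: on $\supp\varphi$ because of this term, and elsewhere by the choice of $\Lambda$. Hence $\E>0$ on the collar for small $\delta$.

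At $t=0$ the inequalities \eqref{attach} hold with $a'=2\Lambda$, because
\[
2\Lambda(2y-\Lambda)=c\varphi^2z-2\Lambda^2<c\varphi^2z-C .
\]
For small $\delta$ we can therefore adjust the boundary metric of $M_1$ and attach the collar along $t=-\delta$. Call the result $M_1'$.

\emph{Cutting out a sphere.}
Let $M_2$ be $M_1'\cup_\Sigma W$ with the open ball $\mathcal B\setminus\partial\mathcal B$ removed. Its data are smooth. Indeed, near $\Sigma\setminus\supp\zeta$ both sides carry the same product data, and near $\supp\zeta$ the manifold $M_2$ coincides with $M_1'$.

The boundary of $M_2$ is $(S^m,\gamma_{\mathcal B})$. On it $\alpha=0$, $\theta_+\ge1$ and $\theta_-\ge2y-2\Lambda$, where $y$ is extended by zero outside $D$. So $(\gamma_{\mathcal B},2y-2\Lambda)$ is realized. Proposition~\ref{round} now bounds $\int_D\varphi^2z\,dv_\sigma$ from above, independently of $z$.

On $D$ the density $dv_\sigma/dv_\gamma$ is a fixed positive smooth function, and its square root can be absorbed into $\varphi$. Hence $\int\varphi^2z\,dv_\gamma\le C(\varphi)$ for every $\varphi\in C_c^\infty(D)$. Finally, cover $\Sigma$ by finitely many such discs $D_i$. Choose $\varphi_i\in C_c^\infty(D_i)$ with $\sum\varphi_i^2=1$, and add the inequalities.
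\end{proof}

This completes the proofs of Theorems~\ref{A} and~\ref{C}.

\section{Proof of Theorem \ref{B}}

We construct a band which expands a disc of radius $\rho$ in its inner boundary to a disc of unit size in its outer boundary. Since $q<p=2m/n$, we can fix $a$ with
\[
n/2<a<m/q .
\]
The band depends on parameters $\rho,\delta\in(0,1)$. All constants below are independent of them.

\subsection*{The slices}
Let $\gamma_0$ be a metric on $S^m$ containing an isometric copy of the Euclidean ball $\{|x|\le10\}$. Let $\nu$ be a smooth convex nondecreasing function on $[0,\infty)$ with $\nu=1$ on $[0,1]$ and $\nu(y)=y/2$ for $y\ge3$. Then $0\le y\nu'\le\nu$. For $0<r\le2$ and $|x|\le7$ put
\[
d=r\,\nu(|x|/r),\qquad Z=x/d .
\]
Both are independent of $r$ for $|x|\ge6$. Extend them to the rest of $S^m$ independently of $r$, with $d>0$ and with $Z=0$ outside $\{|x|\le8\}$.

On $\{|x|\le7\}$ the function $d$ is homogeneous of degree one in $(x,r)$ and comparable to $r+|x|$. Also $d\ge r$ and $\partial_rd\ge0$. Euler's relation gives
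\begin{equation}\label{Dd}
(\partial_r+Z)d=1+(1-r/d)\,\partial_rd\ge1 .
\end{equation}
In this region $\nabla Z$ is symmetric. It has $m-1$ eigenvalues equal to $1/d$, and the remaining one lies in $[0,1/d]$.

For $r\in[\rho,\rho+1]$ let $\phi_r$ be the flow of $Z$ with $\phi_\rho=\mathrm{id}$, and put
\[
\gamma_r=e^{2L(r-\rho)}\phi_r^*\gamma_0,\qquad\chi=\tfrac12\partial_r\gamma_r,\qquad\vartheta=\tr_{\gamma_r}\chi=mL+\dv Z .
\]
We pull back functions of $(x,r)$ by $\phi_r$, so the $r$-derivative on the band corresponds to $\partial_r+Z$. Fix $L$ so large that all eigenvalues of $\chi$ are at least $1$. They are at most $1/d+C$. By homogeneity, and since $m\ge2$, we have on all of $S^m$
\begin{equation}\label{theta}
\frac{c}d\le\vartheta\le\frac Cd,\qquad\vartheta^2+|\chi|^2\le\vartheta\Bigl(\frac nd+C\Bigr),\qquad
\frac{|\nabla^j\vartheta|}\vartheta+\frac{|\nabla^jd|}d\le\frac C{d^j}\quad(j=1,2).
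\end{equation}

\subsection*{The metric}
Fix a cutoff $0\le\zeta\le1$, supported in the open unit ball and equal to $1$ on $\{|x|\le\frac12\}$. Put $U=1-(1-\delta)\zeta(x/r)$, extended by $1$. Then $\delta\le U\le1$ and $|\nabla^jU|\le Cd^{-j}$ for $j=1,2$. Since $Z=x/r$ on $\{|x|\le r\}$, the function $U$ is constant along the flow. For constants $L',\Lambda$ define
\[
\mathsf H=\frac{\Lambda e^{-L'(r-\rho)}}{d^{\,a}\,U},\qquad u=\frac\vartheta{\mathsf H},\qquad g=u^2dr^2+\gamma_r .
\]
The slices have mean curvature $\mathsf H$, and
\[
R_g=R_{\gamma_r}-2\frac{\Delta_{\gamma_r}u}u+\frac1{u^2}\bigl(-2\vartheta\,\partial_r\log\mathsf H-\vartheta^2-|\chi|^2\bigr).
\]
By \eqref{Dd}, $-\partial_r\log\mathsf H\ge L'+a/d-C$ everywhere. Fix $L'$ large. Then \eqref{theta} shows that the last bracket is at least $(2a-n)\vartheta/d\ge c\vartheta^2$. Also $|R_{\gamma_r}|\le C$ and $|\Delta_{\gamma_r}u|/u\le C/(d^2U)$. Hence
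\[
R_g\ge\frac{c\Lambda^2}{d^{2a}U^2}-\frac C{d^2U},
\]
with $c,C$ independent of $\Lambda$. Since $a>1$, $d\le C$ and $U\le1$, we can fix $\Lambda$ so that $R_g>0$ for all $\rho$ and $\delta$.

\subsection*{The boundary}
The inner boundary is $(S^m,\gamma_0)$, and there $H=-\mathsf H$. The outer boundary is isometric to $(S^m,e^{2L}\gamma_0)$, and there $H=\mathsf H>0$. Choose $\delta=\rho^{m/q-a}$. Since $aq<m$,
\[
\int H_-^q\le C+C\int_{|x|\le7}|x|^{-aq}\,dx+C\delta^{-q}\rho^{m-aq}\le C .
\]
In particular $\int H_-\le C$. On the part $\{|x|\le\frac12\}$ of the outer boundary we have $H\ge c/\delta$. Therefore $\int H\ge c/\delta-C\to\infty$ as $\rho\to0$.

Finally, over $S^m\setminus\{|x|\le9\}$ the flow is the identity, and the metric $g$, written in the variable $r-\rho\in[0,1]$, does not depend on $\rho$ or $\delta$. In this region remove a fixed tunnel with rounded edges, joining the two boundary components. The result is an $n$-ball with $R>0$ whose boundary metric is, up to isometry, independent of $\rho$. The integrals of $H$ and $H_-^q$ change by fixed amounts. This proves Theorem~\ref{B}. \qed

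\begin{thebibliography}{99}

\bibitem{Baer1} C.~B\"ar, \emph{Upper bound for the total mean curvature of spin fill-ins}, arXiv:2601.06713.

\bibitem{Baer2} C.~B\"ar, \emph{The lower mean curvature bound in Gromov's mean-of-the-mean-curvature conjecture}, arXiv:2609.01189.

\bibitem{BB} C.~B\"ar and W.~Ballmann, \emph{Boundary value problems for elliptic differential operators of first order}, Surv. Differ. Geom. \textbf{17} (2012), 1--78.

\bibitem{BJ} H.~Bray and J.~Jauregui, \emph{A geometric theory of zero area singularities in general relativity}, Asian J. Math. \textbf{17} (2013), 525--559.

\bibitem{BK} H.~Bray and M.~Khuri, \emph{P.D.E.'s which imply the Penrose conjecture}, Asian J. Math. \textbf{15} (2011), 557--610.

\bibitem{BW} S.~Brendle and Y.~Wang, \emph{On the spacetime positive energy theorem in arbitrary dimension}, arXiv:2604.18561.

\bibitem{Eichmair} M.~Eichmair, \emph{The Jang equation reduction of the spacetime positive energy theorem in dimensions less than eight}, Comm. Math. Phys. \textbf{319} (2013), 575--593.

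\bibitem{FHH} G.~Frenck, B.~Hanke and S.~Hirsch, \emph{Surgery and total mean curvature}, arXiv:2601.10617.

\bibitem{GT} D.~Gilbarg and N.~Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.

\bibitem{Gromov} M.~Gromov, \emph{Four lectures on scalar curvature}, in Perspectives in Scalar Curvature, Vol.~1, World Scientific, 2023, 1--514.

\bibitem{HKLZ} S.~Hirsch, M.~Khuri, M.~Lesourd and Y.~Zhang, \emph{The hyperboloidal and spacetime positive mass theorem in all dimensions}, arXiv:2604.24746.

\bibitem{KKL} D.~Kazaras, M.~Khuri and M.~Lin, \emph{The positive mass theorem for creased initial data}, arXiv:2508.17585.

\bibitem{LY} C.-C.~M.~Liu and S.-T.~Yau, \emph{Positivity of quasi-local mass II}, J. Amer. Math. Soc. \textbf{19} (2006), 181--204.

\bibitem{MM} C.~Mantoulidis and P.~Miao, \emph{Total mean curvature, scalar curvature, and a variational analog of Brown--York mass}, Comm. Math. Phys. \textbf{352} (2017), 703--718.

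\bibitem{Miao} P.~Miao, \emph{Positive mass theorem on manifolds admitting corners along a hypersurface}, Adv. Theor. Math. Phys. \textbf{6} (2002), 1163--1182.

\bibitem{Raulot} S.~Raulot, \emph{Dirac eigenvalues and spacetime mean curvature estimates for DEC spin fill-ins}, arXiv:2609.08720.

\bibitem{Sauter} J.~Sauter, \emph{Foliations of null hypersurfaces and the Penrose inequality}, Ph.D. thesis, ETH Z\"urich, 2008.

\bibitem{SY} R.~Schoen and S.-T.~Yau, \emph{Proof of the positive mass theorem. II}, Comm. Math. Phys. \textbf{79} (1981), 231--260.

\bibitem{ST} Y.~Shi and L.-F.~Tam, \emph{Positive mass theorem and the boundary behaviors of compact manifolds with nonnegative scalar curvature}, J. Differential Geom. \textbf{62} (2002), 79--125.

\bibitem{SWW} Y.~Shi, W.~Wang and G.~Wei, \emph{Total mean curvature of the boundary and nonnegative scalar curvature fill-ins}, J. Reine Angew. Math. \textbf{784} (2022), 215--250.

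\bibitem{WW} W.~Wang and G.~Wei, \emph{Diffusion and reaction in the quasi-spherical equation: mean curvature deformations for fill-ins}, arXiv:2609.13999.

\bibitem{Unb} \emph{Unbounded total mean curvature with prescribed boundary metric}, arXiv:2611.04762.

\end{thebibliography}
\end{document}
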